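\documentclass[twoside, 11pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\title[Compact moduli spaces of minimal surfaces]{Compact moduli spaces of complete embedded minimal surfaces: counterexamples to a conjecture of Ros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ros conjectured that the moduli space of complete embedded minimal surfaces in $\R^3$ with finite total curvature, genus $g$ and $r\geq 4$ ends is non-compact whenever it is non-empty. We show that this is false for $r=4$ and for infinitely many other $r$, and that it is false for every $r\geq 4$ if the Hoffman--Meeks conjecture holds.
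\end{abstract}

\maketitle

\section{Introduction}

In the following theorem, $\M(g,r)$ is the space of connected, complete, embedded minimal surfaces in $\R^3$ with finite total curvature, genus $g$ and $r$ horizontal ends, modulo translations and dilations.

\begin{theorem}\label{Main}
Let $g(r)$ be the least genus for which $\M(g,r)$ is non-empty. Then $\M(g(r),r)$ is compact in each of the following cases.
\begin{enumerate}
\item For $r=4$. Here $g(4)$ is $1$ or $2$.
\item For infinitely many values of $r$.
\item For every $r\geq4$, if the Hoffman--Meeks conjecture holds. In that case $g(r)=r-2$.
\end{enumerate}
In particular, a moduli space with at least four ends can be both non-empty and compact.
\end{theorem}

The proof rests on a restriction on the ways in which these surfaces degenerate, valid in every genus.

\begin{theorem}\label{Defect}
Let $r\geq4$ and suppose that $\M(g,r)$ is not compact. Then there are two or more surfaces $M_\alpha\in\M(g_\alpha,r_\alpha)$, with $2\leq r_\alpha\leq r$, such that
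\begin{align}
\sum_\alpha (g_\alpha+r_\alpha-1)&=g+r-1,\label{Degrees}\\
\sum_\alpha (r_\alpha-2-g_\alpha)&\geq (r-2-g)+1.\label{Defects}
\end{align}
\end{theorem}

Few of the spaces $\M(g,r)$ are understood. Schoen \cite{Sc} showed that the catenoid is the only example with two ends, and L\'opez and Ros \cite{LR} that it is the only non-flat example of genus zero. Costa \cite{Co} identified $\M(1,3)$ with the one-parameter family of Costa--Hoffman--Meeks tori, which is not compact; see \cite{HK}. Examples with many ends were constructed by Kapouleas \cite{Ka} and Traizet \cite{Tr02}. The Hoffman--Meeks conjecture states that, for $r\geq3$, the space $\M(g,r)$ is non-empty exactly when $r\leq g+2$. Meeks, P\'erez and Ros \cite{MPR} proved that $r$ is bounded in terms of $g$.

Ros \cite{Ros95} described the possible limits of a sequence in $\M(g,r)$ and deduced that $\M(1,r)$ is compact for $r\geq5$. Traizet \cite{Tr04} found a balancing condition for these limits and used it to prove further compactness theorems. To our knowledge, none of the spaces previously shown to be compact is known to be non-empty, apart from those of the plane and the catenoid. Ros \cite{Ros06} conjectured that for $r\geq4$ a non-empty $\M(g,r)$ is never compact; we take the statement in the form recorded by Kleene and M\o ller \cite{KM}. The conjecture motivates their construction of non-compact families of immersed four-ended surfaces of large genus. Theorem \ref{Main} disproves it.

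Three comments on the scope of these results are in order.
\begin{enumerate}
\item We do not decide whether an embedded minimal torus with four ends exists. If none does, the counterexample with four ends is $\M(2,4)$; otherwise it is $\M(1,4)$. For a similar reason the infinite set in part (2) is not explicit.
\item If the inequality $r\leq g+2$ ever fails, then $\M(g(r),r)$ is compact for the least $r$ at which it fails (Corollary \ref{Least}). So Ros's conjecture would have implied the inequality. Theorem \ref{Main} closes this route to it.
\item Inequality \eqref{Defects} places no obstruction on degeneration when $g\geq r-1$. Traizet's examples \cite{Tr02} give non-compact spaces in high genus, and nothing here conflicts with the embedded families anticipated in \cite{KM}.
\end{enumerate}

\section{Outline}

By Ros's theorem, a divergent sequence in $\M(g,r)$ looks like $r$ almost flat sheets joined by small copies of simpler surfaces, which we call pieces. We record the vertical flux across each gap between consecutive sheets. Embeddedness makes this flux a concave function of the gap.

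The pieces also exert forces on one another. Pieces in the same gap repel, and pieces in adjacent gaps attract. In Section \ref{Balancing} we prove that repulsion and attraction cancel between any two gaps that are each crossed by a single piece. This is a form of the quadratic relation that follows from Traizet's force equations \cite{Tr02, Tr04}. We prove it directly, because we need it for parts of the surface and for pieces whose sizes and distances have unrelated scales. In Section \ref{Counting} we show that concavity makes attraction dominate unless there are many pieces. This proves Theorem \ref{Defect}.

It remains to show that the relevant spaces are non-empty. Surfaces of genus $g$ with $g+2$ ends, embedded outside a compact set, were constructed by Wohlgemuth \cite{Wo} for $g=2$ and by Weber and Wolf \cite{WW} for odd $g$. As noted in \cite{MPR}, the work of Weber and Wolf does not prove that their surfaces are embedded. We prove this in Section \ref{Towers} by comparing two Jacobi fields. Section \ref{GenusTwo} gives a short solution of the period problem for $g=2$, so that only part (2) of Theorem \ref{Main} depends on \cite{WW}. The proof of Theorem \ref{Main} is completed in Section \ref{Finding}.

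\section{Preliminaries}

\subsection{Basic notation}
We write $X=(x_1,x_2,x_3)$ for a point of $\R^3$, $X'=(x_1,x_2,0)$ for its horizontal part, and $N$ for the unit normal of a surface. We use the following standard facts; see \cite{HK, PR}.

A surface $M\in\M(g,r)$ is properly embedded. Each end is the graph of a function
\begin{equation}\label{End}
u=a\log|X'|+b+O(|X'|^{-1}),
\end{equation}
and this expansion may be differentiated. The vertical flux of the end is $2\pi a$. When the ends are ordered by height, their growth rates satisfy $a_1\leq\dots\leq a_r$ and $\sum a_s=0$. If $M$ is not flat, then $r\geq2$ and $a_1<0$.

We call $\ell=r-1$ the \emph{length} of $M$ and $d=g+\ell$ its \emph{degree}. The total curvature is $-4\pi d$. For non-flat $M$ we have $d\geq\ell$, with equality only for the catenoid \cite{LR}.

As in \cite{Ros95}, the space $\M(g,r)$ is \emph{compact} if every sequence in it has a subsequence which, after translations and dilations, converges to an element of $\M(g,r)$, smoothly on compact sets and with multiplicity one.

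\subsection{Weak limits}

\begin{theorem}[Ros \cite{Ros95}; see also \cite{PR, Tr04}]\label{Weak}
Let $M_n$ be a sequence in $\M(g,r)$, $r\geq3$. After passing to a subsequence, there are finitely many non-flat surfaces $M_\alpha\in\M(g_\alpha,r_\alpha)$, points $p_{\alpha,n}$ and scales $\lambda_{\alpha,n}>0$ with the following properties.
\begin{enumerate}
\item The total curvatures of the $M_\alpha$ add up to that of $M_n$.
\item The surfaces $\lambda_{\alpha,n}^{-1}(M_n-p_{\alpha,n})$ converge to $M_\alpha$, smoothly on compact sets and with multiplicity one.
\item For every large $R$ and all sufficiently large $n$, the balls $B_{\alpha,n}$ with center $p_{\alpha,n}$ and radius $R\lambda_{\alpha,n}$ are disjoint. The part of $M_n$ outside them has $r$ components. Each contains one end of $M_n$ and is a graph over the exterior of finitely many disjoint convex discs in the horizontal plane.
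\end{enumerate}
\end{theorem}

We call the $M_\alpha$ \emph{pieces} and the components in (3) \emph{sheets}. The sheets $\Omega_{1,n},\dots,\Omega_{r,n}$ are ordered by the heights of their ends. We write $\ell_\alpha$ and $d_\alpha$ for the length and degree of $M_\alpha$, so that $\sum d_\alpha=d$.

\begin{lemma}\label{Interval}
The piece $M_\alpha$ is attached to $r_\alpha$ consecutive sheets, along one curve each, in the order of its own ends.
\end{lemma}

\begin{proof}
The set $M_n\cap\partial B_{\alpha,n}$ consists of $r_\alpha$ almost horizontal, almost round circles. Their projections all enclose $p_{\alpha,n}'$, so they belong to different sheets. They bound disjoint graphical discs in $B_{\alpha,n}$. Adding all such discs to the sheets produces $r$ disjoint entire graphs, ordered as the ends are. The ball $B_{\alpha,n}$ meets exactly those graphs to which $M_\alpha$ is attached. Since the ball is connected, these graphs are consecutive.
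\end{proof}

If there is only one piece, then it has $r$ ends and genus $g$, and $M_n$ converges in $\M(g,r)$. So a non-compact $\M(g,r)$ contains a sequence with at least two pieces. After passing to a subsequence we assume that the pattern of attachments is independent of $n$.

\begin{definition}
For $1\leq i\leq\ell$, \emph{gap} $i$ lies between sheets $i$ and $i+1$. A piece \emph{covers} gap $i$ if it is attached to both of these sheets. It \emph{passes through} sheet $s$ if it covers gaps $s-1$ and $s$. We let $m(i)$ be the number of pieces covering gap $i$, and $k(s)$ the number passing through sheet $s$. Gap $i$ is \emph{simple} if $m(i)=1$.
\end{definition}

Thus $M_\alpha$ covers $\ell_\alpha$ consecutive gaps and passes through $\ell_\alpha-1$ sheets. We have $k(1)=k(r)=0$, and $m(i)\geq1$ because $M_n$ is connected.

\section{The balancing identity}\label{Balancing}

Dilate $M_n$ so that $\max_\alpha\lambda_{\alpha,n}=1$, and pass to a subsequence with $\lambda_{\alpha,n}\to\lambda_\alpha\in[0,1]$. Let $a_{\alpha,s}$ be $\lambda_\alpha$ times the growth rate of the end of $M_\alpha$ attached to sheet $s$, and let $a_{\alpha,s}=0$ if there is no such end. For $0\leq i\leq r$ set
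\[
a_s=\sum_\alpha a_{\alpha,s},\qquad f_\alpha(i)=-\sum_{s\leq i}a_{\alpha,s},\qquad f=\sum_\alpha f_\alpha .
\]
Pieces with $\lambda_\alpha=0$ have $f_\alpha=0$, but they are still counted in $m(i)$ and $k(s)$.

\begin{proposition}\label{Profile}
The following statements hold.
\begin{enumerate}
\item Each $f_\alpha$ is non-negative and vanishes off the gaps covered by $M_\alpha$.
\item The function $f$ is concave, $f(0)=f(r)=0$, and $f(i)>0$ for $1\leq i\leq\ell$.
\item Let $T<T'$, where each of $T,T'$ is a simple gap or one of $0,r$. Then
\begin{equation}\label{Balance}
\sum_{T<s\leq T'}a_s^2=\sum_{T<s\leq T'}\ \sum_\alpha a_{\alpha,s}^2 .
\end{equation}
\end{enumerate}
\end{proposition}

We will often use the following consequence of (2):
\begin{equation}\label{Concave}
f(i')\geq\frac{r-i'}{r-i}f(i),\qquad f(i)\geq\frac{i}{i'}f(i')\qquad(0<i\leq i'<r).
\end{equation}
The proof of the proposition needs two lemmas.

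\begin{lemma}\label{GraphIdentity}
Let $\Omega$ be a minimal graph over the exterior of finitely many disjoint discs, with an end of growth rate $a$. For a boundary curve $\Gamma$, let $|\Delta_\Gamma|$ be the area enclosed by its projection and $\mathbf n$ the conormal pointing into $\Omega$. For $p\in\R^3$ put
\[
v_p(\Gamma)=2|\Delta_\Gamma|-\int_\Gamma (X-p)'\cdot\mathbf n .
\]
Then
\begin{equation}\label{Identity}
\int_\Omega(1-|N_3|)^2=\sum_\Gamma v_p(\Gamma)-\pi a^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\Div_\Omega (X-p)'=1+N_3^2=(1-|N_3|)^2+2|N_3|.
\]
Integrate over the part of $\Omega$ where $|(X-p)'|<\varrho$. The integral of $2|N_3|$ is twice the projected area, namely $2\pi\varrho^2-2\sum|\Delta_\Gamma|$. By \eqref{End}, the outer boundary term is $2\pi\varrho^2-\pi a^2+o(1)$. Now let $\varrho\to\infty$.
\end{proof}

\begin{lemma}\label{Quartic}
There is a constant $c$ such that, for every large $R$,
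\[
\limsup_{n\to\infty}\int_{\Omega_{s,n}}(1-|N_3|)^2\leq cR^{-2}.
\]
\end{lemma}

\begin{proof}
Write the sheet as the graph of $u$, and let $n$ be large. By \eqref{End} and smooth convergence, $|\nabla u|\leq c/R$ on the part of the sheet within distance $4R\lambda_{\alpha,n}$ of $p_{\alpha,n}$, for each attached piece. Since $\nabla u\to0$ at infinity, the maximum principle gives the same bound on the whole sheet.

Choose a cutoff $\chi$ which vanishes near the holes, equals $1$ outside the discs of radius $3R\lambda_{\alpha,n}$ about their centers, and has gradient at most $c/(R\lambda_{\alpha,n})$ in each such disc. As $\lambda_{\alpha,n}\leq1$,
\[
\big\||\nabla\chi||\nabla u|\big\|_{L^{4/3}}\leq cR^{-1/2}.
\]
The field $V=\chi\nabla u$ is defined on $\R^2$ and tends to zero at infinity, and $DV\in L^{4/3}$ by \eqref{End}. The minimal surface equation gives $|\Delta u|\leq|\nabla u|^2|D^2u|$, so
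\[
|\Div V|+|\curl V|\leq c|\nabla\chi||\nabla u|+cR^{-2}|DV| .
\]
For large $R$, the Calder\'on--Zygmund and Sobolev inequalities yield
\[
\|V\|_{L^4}\leq c\|DV\|_{L^{4/3}}\leq cR^{-1/2}.
\]
The set where $\chi\neq1$ has area at most $cR^2$. Hence $\int|\nabla u|^4\leq cR^{-2}$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Profile}]
The growth rates of $M_\alpha$ are non-decreasing and have sum zero. This gives (1), and shows that $f_\alpha\not\equiv0$ when $\lambda_\alpha=1$. By conservation of vertical flux on each sheet, $a_s$ is the limit of the growth rate of the $s$-th end of $M_n$. So $a_s$ is non-decreasing, $f$ is concave, and (2) follows.

For (3) it suffices to treat $T=0$ and subtract. If $T'$ is a simple gap, let $M_\beta$ be the piece covering it. If $T'=r$, let $M_\beta$ be any piece. Let $\Gamma_{\alpha,s}$ be the curve along which $M_\alpha$ is attached to $\Omega_{s,n}$. Apply \eqref{Identity} with $p=p_{\beta,n}$ to the sheets $s\leq T'$ and add the results. We have
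\[
v_{p_{\beta,n}}(\Gamma_{\alpha,s})=v_{p_{\alpha,n}}(\Gamma_{\alpha,s})-(p_{\alpha,n}-p_{\beta,n})'\cdot\int_{\Gamma_{\alpha,s}}\mathbf n .
\]
The last term vanishes for $\alpha=\beta$. Any other piece that occurs has all its boundary curves on the sheets $s\leq T'$. The total flux out of $M_n\cap B_{\alpha,n}$ is zero, so for such a piece the last terms cancel exactly.

As $n\to\infty$, the quantity $v_{p_{\alpha,n}}(\Gamma_{\alpha,s})$ tends to $\lambda_\alpha^2v_0(\Gamma)$, where $\Gamma$ is the corresponding curve of $M_\alpha\cap\partial B_R(0)$. Applying \eqref{Identity} to the end of $M_\alpha$ bounded by $\Gamma$ shows that this limit is $\pi a_{\alpha,s}^2+O(R^{-2})$. By Lemma \ref{Quartic}, the two sides of \eqref{Balance} differ by $O(R^{-2})$. They do not depend on $R$, so they are equal.
\end{proof}

\section{Counting the pieces of a weak limit}\label{Counting}

Throughout this section $r\geq4$.

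\begin{definition}
A \emph{run} is a pair $(T,T')$ as in Proposition \ref{Profile}(3) such that $T'\geq T+2$ and no gap strictly between $T$ and $T'$ is simple. Its \emph{excess} is the non-negative integer
\[
e=\sum_{T<i<T'}(m(i)-2)+\sum_{T<s\leq T'}k(s).
\]
The run is \emph{interior} if $T\neq0$ and $T'\neq r$. It is \emph{terminal} if exactly one of $T=0$ and $T'=r$ holds.
\end{definition}

\begin{proposition}\label{Runs}
The following statements hold.
\begin{enumerate}
\item Two adjacent simple gaps are covered by the same piece.
\item A terminal run has $e\geq1$.
\item An interior run has $e\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Summing over ordered pairs, set
\[
\cR(i)=\sum_{\alpha\neq\beta}f_\alpha(i)f_\beta(i),\qquad
\cK(s)=\sum_{\alpha\neq\beta}f_\alpha(s-1)f_\beta(s).
\]
These measure the repulsion in gap $i$ and the attraction across sheet $s$. Both are non-negative. Since $a_{\alpha,s}=f_\alpha(s-1)-f_\alpha(s)$,
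\[
a_s^2-\sum_\alpha a_{\alpha,s}^2=\cR(s-1)+\cR(s)-2\cK(s).
\]
Also $\cR$ vanishes at $0$, at $r$ and at simple gaps. So \eqref{Balance} becomes
\begin{equation}\label{RK}
\sum_{T<i<T'}\cR(i)=\sum_{T<s\leq T'}\cK(s).
\end{equation}
We will use two facts:
\begin{equation}\label{RKBounds}
\cR(i)\leq\Big(1-\frac1{m(i)}\Big)f(i)^2,\qquad \cK(s)=f(s-1)f(s)\ \text{ if }k(s)=0 .
\end{equation}
Equality in the first requires the pieces covering gap $i$ to have equal values of $f_\alpha(i)$.

For (1), take $T'=T+1$ in \eqref{RK}. Then $\cK(T')=0$, so $k(T')\neq0$.

For (2) we may assume that $T=0$, by symmetry. Suppose $e=0$. For $1\leq i<T'$ we have $i\leq r-2$, so \eqref{Concave} and \eqref{RKBounds} give
\[
\cR(i)\leq\tfrac12f(i)^2\leq f(i)f(i+1)=\cK(i+1).
\]
The second inequality is strict at $i=1$, because $r\geq4$ implies $f(2)\geq\frac23f(1)$. This contradicts \eqref{RK}.

For (3), suppose $e\leq1$. Each gap $i$ of the run satisfies $2\leq i\leq r-2$, so $f(i\pm1)\geq\frac12f(i)$. Hence
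\begin{equation}\label{Charge}
\cK(s)\geq\tfrac12f(i)^2\quad\text{if } s\in\{i,i+1\}\text{ and }k(s)=0 .
\end{equation}
There are two cases.

Suppose first that $k(s)=0$ for all sheets of the run. Then $m(i)=2$ for all its gaps, except possibly for one gap $i_0$ with $m(i_0)=3$. If there is no exception, let $i_0$ be any gap of the run. By \eqref{RKBounds} and \eqref{Charge},
\[
\cR(i)\leq\cK(i)\quad(i<i_0),\qquad \cR(i)\leq\cK(i+1)\quad(i>i_0),
\]
and
\[
\cR(i_0)\leq\tfrac23f(i_0)^2<\cK(i_0)+\cK(i_0+1).
\]
Adding these contradicts \eqref{RK}.

Otherwise $m(i)=2$ for all gaps of the run, $k(s_0)=1$ for one sheet $s_0$, and $k(s)=0$ for the others. Then
\[
\cR(i)\leq\tfrac12f(i)^2\leq\cK(i)\quad(i<s_0),\qquad
\cR(i)\leq\tfrac12f(i)^2\leq\cK(i+1)\quad(i\geq s_0).
\]
None of these inequalities involves $\cK(s_0)$. So \eqref{RK} forces $\cK(s_0)=0$ and equality in all of them. At least one of the gaps $s_0-1$, $s_0$ lies in the run, and by equality its two pieces each carry half of $f$ there. This gives $\cK(s_0)\geq\frac12f(s_0-1)f(s_0)>0$, a contradiction.
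\end{proof}

\begin{proof}[Proof of Theorem \ref{Defect}]
Take a sequence in $\M(g,r)$ with at least two pieces. Theorem \ref{Weak}(1) is \eqref{Degrees}, and $r_\alpha\leq r$ by Lemma \ref{Interval}. Counting the gaps that each piece covers and the sheets it passes through, we get
\begin{equation}\label{Count}
\sum_\alpha(2\ell_\alpha-1)-(2\ell-1)=\sum_{i=1}^{\ell}(m(i)-1)+\sum_{s=2}^{\ell}(k(s)-1).
\end{equation}
Simple gaps contribute nothing to the right side. By Proposition \ref{Runs}(1), neither do sheets between two simple gaps.

The remaining terms are grouped by runs. An interior run contributes $e-1$, a terminal run contributes $e$, and the run $(0,r)$, if it occurs, contributes $e+1$. By Proposition \ref{Runs}, each contribution is at least $1$. There is at least one run, since otherwise Proposition \ref{Runs}(1) would leave only one piece. So the left side of \eqref{Count} is at least $1$. Since $2\ell-1-d=r-2-g$, and likewise for each piece, subtracting \eqref{Degrees} gives \eqref{Defects}.
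\end{proof}

\begin{corollary}\label{Least}
Let $r\geq4$ and $g(r)\leq r-2$. Suppose that $r'\leq g'+2$ whenever $r'<r$ and $\M(g',r')$ is non-empty. Then $\M(g(r),r)$ is compact.
\end{corollary}

\begin{proof}
Otherwise apply Theorem \ref{Defect}. By \eqref{Degrees}, a piece with $r$ ends would have genus less than $g(r)$. So all pieces have fewer than $r$ ends, and the left side of \eqref{Defects} is at most $0$. The right side is at least $1$.
\end{proof}

\section{Embeddedness of the Costa towers}\label{Towers}

\subsection{The Weierstrass data}
Fix $g\geq1$, a number $\mu>0$, and numbers $0<P_1<\dots<P_g$ and $0<Q_1<\dots<Q_g$. On the upper half-plane $\mathbb H$ define $G$ by
\begin{equation}\label{Data}
G^2=\frac{\mu}{t}\prod_{j=1}^g\left(\frac{(P_j-t)^3}{Q_j+t}\right)^{(-1)^{j-1}},\qquad G>0\text{ on }(0,P_1).
\end{equation}
Write $w=\log t=x+iy$, with $0<y<\pi$, and $G=e^{h-i\nu}$, with $\nu=0$ on $(0,P_1)$. The Gauss map $G$ and the height differential $dw$ define a conformal minimal immersion of $\mathbb H$. With $\zeta=x_1+ix_2$, it is given by $x_3=x$ and
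\begin{equation}\label{Zeta}
d\zeta=\tfrac12\big(G^{-1}dw-\overline{G\,dw}\big)=e^{i\nu}\big(-\sinh h\,dx+i\cosh h\,dy\big).
\end{equation}
Its unit normal is $N=(e^{i\nu}\sech h,\tanh h)$.

The points $0$, $P_j$, $\infty$ and $-Q_j$ divide the real axis into arcs. Moving away from $0$, the bounded harmonic function $\nu$ takes the values $0,\frac{3\pi}2,0,\dots$ on the positive arcs and $\frac\pi2,\pi,\frac\pi2,\dots$ on the negative arcs. Hence
\begin{equation}\label{NuRange}
0<\nu<\tfrac{3\pi}{2}\quad\text{in }\mathbb H .
\end{equation}
On an arc with $\nu\in\{0,\pi\}$, the function $x_2$ is constant and $\partial_yx_1=0$. On the other arcs, $x_1$ is constant and $\partial_yx_2=0$.

\begin{definition}
The data \eqref{Data} \emph{solve the period problem} if, for a suitable constant of integration in $\zeta$, all of these constant values are zero.
\end{definition}

In that case, reflection in the planes $\{x_1=0\}$ and $\{x_2=0\}$ extends the immersion to the hyperelliptic curve of $G$, punctured at $0$, $\infty$ and the $P_j$. This curve has $2g+2$ branch points, and so has genus $g$. The immersion is regular at $-Q_j$, where $dw$ has a simple zero and $G$ has a simple zero or pole. It has catenoidal ends at $0$ and $\infty$ and planar ends at the $P_j$, all horizontal. Following \cite{WW}, we call the resulting complete minimal surface a \emph{Costa tower} of genus $g$.

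The existence theorem for the surfaces $CT_g$ of Weber and Wolf reads as follows in this notation.

\begin{theorem}[Weber--Wolf \cite{WW}]\label{WeberWolf}
For every odd $g$ there are data \eqref{Data} which solve the period problem.
\end{theorem}

\subsection{The Jacobi field of a rotation}

\begin{proposition}\label{Embedded}
Every Costa tower of genus $g$ is embedded, and so belongs to $\M(g,g+2)$.
\end{proposition}

\begin{proof}
We first record the behavior at an end. Let $\tau$ be a local coordinate with $\tau^2$ equal to $t$, $1/t$ or $t-P_j$. By \eqref{Data} and \eqref{Zeta}, $\zeta$ is a constant plus a series in odd powers of $\tau$ and $\bar\tau$. The real and imaginary parts of the constant are the constant values of $x_1$ and $x_2$ on the two adjacent arcs, so the constant is zero. The leading terms give
\begin{equation}\label{EndExpansion}
\zeta=c|\tau|^{-1}e^{i\psi}+O(|\tau|),\qquad \nu=\nu_0+O(|\tau|^2),
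\end{equation}
where $c>0$, and where $\psi\in[0,\frac\pi2]$ and $\nu_0$ are as follows:
\[
\begin{array}{lll}
\text{at }0,\text{ and at }\infty\text{ for even }g:&\psi=y/2,&\nu_0=\psi;\\
\text{at }\infty\text{ for odd }g:&\psi=(\pi-y)/2,&\nu_0=\pi+\psi;\\
\text{at }P_j\text{ for odd }j:&\psi=-\frac12\arg(P_j-t),&\nu_0=3\psi;\\
\text{at }P_j\text{ for even }j:&\psi=\frac12\arg(t-P_j),&\nu_0=3\psi.
\end{array}
\]

In particular $x_1$ and $x_2$ have non-negative lower limits at the ends. They vanish at the points $-Q_j$. On each arc, each of them either vanishes or has zero normal derivative. By the maximum principle and Hopf's lemma, both are positive in $\mathbb H$. So we can write $\zeta=\rho e^{i\varphi}$ with $0<\varphi<\frac\pi2$.

Rotation about the vertical axis and translation in the direction $(1,1,0)$ give the Jacobi fields
\[
J=\rho\sin(\nu-\varphi)\sech h,\qquad J_0=\cos(\nu-\tfrac\pi4)\sech h .
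\]
We claim that the set $D=\{J<0\}\subset\mathbb H$ is empty. By \eqref{NuRange}, at a point of $D$ either $0<\nu<\varphi$ or $\pi+\varphi<\nu<\frac{3\pi}2$. In both cases $|\cos(\nu-\frac\pi4)|\geq1/\sqrt2$. So on $D$ the function $q=-J/|J_0|$ is smooth and satisfies
\[
\Div(J_0^2\nabla q)=0,\qquad 0<q\leq-\sqrt2\,\rho\sin(\nu-\varphi).
\]

The quantity $\rho\sin(\nu-\varphi)=\operatorname{Im}(e^{i\nu}\bar\zeta)$ vanishes on $\partial D\cap\mathbb H$ and on the arcs, and it tends to zero at the points $-Q_j$. At an end, \eqref{EndExpansion} gives
\[
\rho\sin(\nu-\varphi)=c|\tau|^{-1}\sin(\nu_0-\psi)+O(|\tau|),
\]
and $\sin(\nu_0-\psi)$ is either $0$ or $\sin2\psi\geq0$. Thus $q$ tends to zero at every boundary point of $D$ in the Riemann sphere. The maximum principle shows that $D$ is empty.

The expansion at $P_1$ shows that $J\not\equiv0$, so $J>0$ in $\mathbb H$ by the strong maximum principle. By \eqref{Zeta},
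\[
\partial_y\rho=-\sin(\nu-\varphi)\cosh h<0 .
\]
Since $x_3=x$, the pair $(x_3,\rho)$ is injective on the closed half-plane with the ends removed. The four reflected copies of $\mathbb H$ lie over four different open quadrants, and their boundaries meet only where they are glued. So the immersion is injective. It is proper by \eqref{EndExpansion}, and therefore an embedding.
\end{proof}

\section{The period problem in genus two}\label{GenusTwo}

The surface in the next proposition is due to Wohlgemuth \cite{Wo}. We include a proof of existence for the data in the form \eqref{Data}.

\begin{proposition}\label{Two}
There is a Costa tower of genus two. Hence $\M(2,4)$ is non-empty.
\end{proposition}

For $P,Q>1$ take $(P_1,P_2,Q_1,Q_2)=(1/P,P,1/Q,Q)$ and $\mu=P^3/Q$, so that
\[
G^2=\frac1t\left(\frac{1-Pt}{P-t}\right)^3\frac{Q+t}{1+Qt}.
\]
Then $h$ is odd and $\nu$ is even in $x$, so $\zeta(1/\bar t)=\zeta(t)$. The period problem reduces to $\Pi_1=\Pi_2=0$, where
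\[
\Pi_1=x_1|_{(-\infty,-Q)}-x_1|_{(1/P,P)},\qquad \Pi_2=x_2|_{(P,\infty)}-x_2|_{(-Q,-1/Q)} .
\]

To compute $\Pi_1$, integrate \eqref{Zeta} along the unit semicircle and then from $-1$ to $-Q$. This gives
\begin{equation}\label{Pi1}
\Pi_1=\int_0^\pi\cos\theta\,dy+\frac12\int_1^Q\big(e^{h(-s)}-e^{-h(-s)}\big)\frac{ds}s ,
\end{equation}
where $\theta=\frac{3\pi}2-\nu(e^{iy})$. Explicitly,
\begin{gather*}
\theta=3\arctan\Big(\frac{P+1}{P-1}\tan\frac y2\Big)-\arctan\Big(\frac{Q-1}{Q+1}\tan\frac y2\Big)-\frac y2,\\
e^{2h(-s)}=\frac1s\left(\frac{1+Ps}{P+s}\right)^3\frac{|Q-s|}{Qs-1}.
\end{gather*}

To compute $\Pi_2$, integrate along $t=-Qq$, $q\geq1$, and take the constant term in the expansion of $x_2$ at the end $\infty$. On this arc
\[
e^{-h}=\frac{Q}{P^{3/2}}\,\frac{qH}{\sqrt{q-1}},\qquad
H^2=\left(\frac{q+P/Q}{q+1/(PQ)}\right)^3\Big(1-\frac1{Q^2q}\Big).
\]
The primitive $2\sqrt{q-1}$ of $(q-1)^{-1/2}$ has no constant term at infinity. Hence $2QP^{-3/2}\,\Pi_2=I_1-I_2$, where
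\begin{equation}\label{Pi2}
I_1=\frac{Q^2}{P^3}\int_1^\infty\frac{H-1}{\sqrt{q-1}}\,dq,\qquad I_2=\int_1^\infty\frac{\sqrt{q-1}}{q^2H}\,dq .
\end{equation}
By \eqref{Pi1} and \eqref{Pi2}, both periods extend continuously to $P,Q\geq1$.

\begin{lemma}\label{Signs}
The periods have the following signs.
\begin{enumerate}
\item If $P=1$, then $\Pi_2<0$. If $Q=1$, then $\Pi_1<0$.
\item For large $P$, we have $\Pi_2<0$ if $Q\leq P^2/4$, and $\Pi_2>0$ if $Q\geq P^2/2$.
\item For large $P$, we have $\Pi_1>0$ if $P^2/4\leq Q\leq P^2/2$.
\item As $Q\to\infty$ with $P$ bounded, $\Pi_1\to-\infty$ uniformly.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $P=1$, then $H<1$ and so $I_1<0$. If $Q=1$, then for $0<y<\pi$ we have
\[
y<\theta\leq\tfrac{3\pi}2-\tfrac y2<2\pi-y.
\]
So $\cos\theta<\cos y$, and $\Pi_1<0$.

(2) Put $b=Q/P$ and let $P\to\infty$. We use
\[
\int_1^\infty\frac{dq}{q\sqrt{q-1}}=\pi,\qquad\int_1^\infty\frac{\sqrt{q-1}}{q^2}\,dq=\frac\pi2 .
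\]
If $Q\geq P^{3/2}$, then $H-1=(1+o(1))\frac{3}{2bq}$ uniformly in $q$ and $Q$. So $I_1/I_2=(1+o(1))\,3Q/P^2$, which gives the claim in this range.

If $Q\leq P^{3/2}$, we use $H\leq(1+\frac1{bq})^{3/2}$. It gives $I_1\leq\frac{3\pi}{2P}\sqrt{b(1+b)}$. It also gives $H\leq2$ for $q\geq2(1+1/b)$, so $I_2\geq c\sqrt{b/(1+b)}$ with $c>0$ absolute. Since $(1+b)/P\to0$, we get $I_1<I_2$.

(3) Substitute $s=Pq$. Then $P^{-1}e^{2h}\to q(1+q)^{-3}$ as $P\to\infty$, and Fatou's lemma gives
\[
\liminf P^{-1/2}\int_1^Qe^{h}\frac{ds}s\geq\int_0^\infty\frac{dq}{q^{1/2}(1+q)^{3/2}}=2 .
\]
On the other hand,
\[
\frac{e^{-h}}s\leq\Big(\frac1s+\frac1P\Big)^{3/2}\Big(1-\frac sQ\Big)^{-1/2}\leq\sqrt2\,\big(s^{-3/2}+P^{-3/2}\big)\Big(1-\frac sQ\Big)^{-1/2}.
\]
The integral of the right side over $[1,Q]$ is at most
\[
O(1)+2\sqrt2\,QP^{-3/2}\leq O(1)+\sqrt{2P}.
\]
Hence $2\Pi_1\geq(2-\sqrt2-o(1))\sqrt P$.

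(4) For $1\leq s\leq Q$ we have $e^{2h}\leq P^3/s$. So $\int_1^Qe^h\,ds/s$ stays bounded, while $\int_1^Qe^{-h}\,ds/s\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Two}]
Fix $\bar P$ large, and then $\bar Q$ much larger. We follow $(\Pi_1,\Pi_2)$ once around the boundary of $[1,\bar P]\times[1,\bar Q]$, using Lemma \ref{Signs}.

Start at $(\bar P,\bar P^2/4)$, where the value lies in the open fourth quadrant. From there up to $(\bar P,\bar P^2/2)$ we have $\Pi_1>0$, and we arrive in the open first quadrant. From there up to $(\bar P,\bar Q)$ we have $\Pi_2>0$, and we arrive in the open second quadrant. On the rest of the boundary at least one period is negative, so the value returns to the fourth quadrant without meeting the closed first quadrant.

The winding number about the origin is therefore $1$, and $(\Pi_1,\Pi_2)$ vanishes at an interior point. The resulting tower is embedded by Proposition \ref{Embedded}.
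\end{proof}

\section{Finding compact moduli spaces}\label{Finding}

\begin{proof}[Proof of Theorem \ref{Main}, parts (1) and (3)]
By \cite{LR}, a surface with three or more ends has positive genus. So the inequality $r'\leq g'+2$ holds for $r'\leq3$, and $g(4)\geq1$. Proposition \ref{Two} gives $g(4)\leq2$, and Corollary \ref{Least} proves (1). If the Hoffman--Meeks conjecture holds, then $g(r)=r-2$ and Corollary \ref{Least} applies to every $r\geq4$. This proves (3).
\end{proof}

Part (2) must allow for pieces that violate the Hoffman--Meeks inequality. We choose $r$ so that surfaces with $r$ ends are, in a suitable sense, at least as economical as all shorter ones. We then show that extending a piece by attaching other pieces is less economical.

\subsection{Choosing the number of ends}
Let $d(\ell)=g(\ell+1)+\ell$ be the least degree of a surface of length $\ell$, with $d(\ell)=\infty$ if there is none. By Theorem \ref{WeberWolf} and Proposition \ref{Embedded}, $d(\ell)\leq2\ell-1$ for even $\ell$. Hence
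\[
\gamma:=\liminf_{\ell\to\infty}d(\ell)/\ell\in[1,2].
\]
Put $\epsilon_0=10^{-3}$, and choose $L\geq1$ so that $d(\ell)\geq(\gamma-\epsilon_0)\ell$ for $\ell>L$. Call a piece \emph{long} if its length exceeds $L$. Set $j_0=10^4L^3$ and $\epsilon=1/(2j_0)$.

The sequence $d(\ell)-(\gamma+\epsilon)\ell$ is unbounded below. So there are infinitely many $\ell$ such that
\begin{equation}\label{Record}
d(\ell)\leq(\gamma+\epsilon)\ell,\qquad d(\ell)\leq d(\ell')+(\gamma+\epsilon)(\ell-\ell')\quad\text{for all }1\leq\ell'<\ell .
\end{equation}
Part (2) of Theorem \ref{Main} follows from the next proposition.

\begin{proposition}\label{Infinite}
If $\ell$ is sufficiently large and satisfies \eqref{Record}, and $r=\ell+1$, then $\M(g(r),r)$ is compact.
\end{proposition}

Suppose not, and take a sequence with at least two pieces. Their degrees add up to $d(\ell)$, so each has length less than $\ell$. By \eqref{Record}, every piece $M_\beta$ satisfies
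\begin{equation}\label{Budget}
\sum_{\alpha\neq\beta}d_\alpha\leq(\gamma+\epsilon)(\ell-\ell_\beta).
\end{equation}
To estimate sums of degrees, we spread $d_\alpha$ evenly over the gaps covered by $M_\alpha$. Each piece contributes at least $1$ to each gap that it covers, and a long piece contributes at least $\gamma-\epsilon_0$.

\subsection{Most gaps are simple}

\begin{lemma}\label{Short}
Let $T'$ be a simple gap or $r$, and let $F=\max_{i\leq T'}f(i)$. Let $\cB$ be a set of gaps $i<T'$, none of which is covered by a long piece, and suppose that at most $n_0$ pieces cover gaps of $\cB$. Then
\[
\sum_{i\in\cB}f(i)\leq F\sqrt{2L^3n_0}.
\]
\end{lemma}

\begin{proof}
Put $E_\alpha=\sum_{s\leq T'}a_{\alpha,s}^2$. For $s\leq T'$ we have $|a_s|\leq F$, and by concavity $\sum_{s\leq T'}|a_s|\leq2F$. So \eqref{Balance} gives $\sum_\alpha E_\alpha\leq2F^2$. A piece that is not long covers at most $L$ gaps, and satisfies $f_\alpha(i)\leq\sqrt{LE_\alpha}$ for $i<T'$. The claim follows from the Cauchy--Schwarz inequality.
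\end{proof}

\begin{lemma}\label{MostSimple}
For large $\ell$, at most $3\epsilon_0\ell$ gaps are not simple.
\end{lemma}

\begin{proof}
Let $\cB$ be the set of all gaps not covered by a long piece. There are at most $d(\ell)\leq3\ell$ pieces, and \eqref{Concave} gives $f(i)\geq\min(i,r-i)\,r^{-1}\max f$. Lemma \ref{Short} with $T'=r$ now gives $|\cB|^2/\ell=O(\sqrt\ell)$, so $|\cB|=O(\ell^{3/4})$. Summing the contributions to the gaps,
\[
(\gamma+\epsilon)\ell\geq\sum_\alpha d_\alpha\geq(\gamma-\epsilon_0)(\ell-|\cB|)+\sum_{i=1}^\ell(m(i)-1).
\]
Since $\epsilon\leq\epsilon_0$, the claim follows.
\end{proof}

\subsection{The cost of extending a piece}
By Lemma \ref{MostSimple} there is a simple gap $T_0$ within $3\epsilon_0\ell+1$ of $r/2$. Let $M_\beta$ be the piece covering it, and let $j+1,\dots,\ell-j'$ be the gaps that $M_\beta$ covers. Every other piece lies entirely below or entirely above gap $T_0$. Let $W$ be the total degree of those below.

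\begin{lemma}\label{Cost}
If $j\geq1$, then $W>(\gamma+\epsilon)j$.
\end{lemma}

\begin{proof}
Let $T'\leq T_0$ be the first simple gap covered by $M_\beta$. Let $T$ be the preceding simple gap, or $0$ if there is none. Then $T\leq j<T'$, and we set $D=T'-j$. The pieces other than $M_\beta$ cover the gaps $1,\dots,T$ at least once, the gaps $T+1,\dots,j$ at least twice, and the gaps $j+1,\dots,T'-1$ at least once. Hence
\begin{equation}\label{Cover}
W\geq2j-T+D-1 .
\end{equation}

\emph{Step 1: $D\geq3T$.} We may assume $T\geq1$. For large $\ell$, Lemma \ref{MostSimple} gives
\[
\eta:=\frac{T'-T}{r-T'}\leq\frac1{100}.
\]
Let $F_1$ be the maximum of $f$ on $[T,T']$. By \eqref{Concave}, $F_1\leq(1+\eta)f(T')$. By concavity, the increments of $f$ on $[T,T']$ lie between $-f(T')/(r-T')$ and $f(T)/T$. The positive increments add up to $F_1-f(T)$. Therefore
\begin{align*}
\sum_{T<s\leq T'}a_s^2&\leq\frac{f(T)\,(F_1-f(T))}{T}+\frac{(T'-T)f(T')^2}{(r-T')^2}\\
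&\leq\Big(\frac{(1+\eta)^2}{4T}+\frac{\eta^2}{D}\Big)f(T')^2,
\end{align*}
where we used $D\leq T'-T$. On the other hand, $f_\beta$ rises from $0$ to $f(T')$ in $D$ steps. By \eqref{Balance}, the left side is at least $f(T')^2/D$. So
\[
D\geq4T\,\frac{1-\eta}{1+\eta}\geq3T .
\]

\emph{Step 2: $W\geq2j+1$.} This follows from \eqref{Cover} and Step 1 unless $T=0$ and $D=1$. In that case $W=2j$ would force all pieces below $T_0$ to be catenoids, and to cover each of the gaps $1,\dots,j$ exactly twice. Then $(0,T')$ would be a terminal run of excess zero, contrary to Proposition \ref{Runs}(2).

\emph{Step 3: conclusion.} Recall that $\gamma\leq2$. If $j\leq j_0$, Step 2 gives $W>(2+\epsilon)j$. If $j>j_0$ and $D\geq j/10$, then \eqref{Cover} and Step 1 give
\[
W\geq2j+\tfrac23D-1>(2+\epsilon)j .
\]

It remains to treat $j>j_0$ and $D<j/10$. Then $T<j/30$ and $T'\leq2j$. We may assume $W\leq3j$, so at most $3j$ pieces lie below $T_0$. Let $F=\max_{i\leq T'}f(i)$. Since $r-T'\geq r/4$, \eqref{Concave} gives $f(i)\geq F/4$ for $j/2\leq i\leq j$. By Lemma \ref{Short}, the number of gaps in this range not covered by a long piece is at most $4\sqrt{6L^3j}\leq j/10$.

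So at least $2j/5$ of these gaps are covered by a long piece and by a second piece. Each of them receives at least $\gamma+1-\epsilon_0$. Every other gap in $(T,j]$ receives at least $2\geq\gamma$. Hence
\[
W\geq\gamma(j-T)+\tfrac25(1-\epsilon_0)j>(\gamma+\epsilon)j. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Infinite}]
By reflection in a horizontal plane, Lemma \ref{Cost} also applies to the pieces above $T_0$, with $j'$ in place of $j$. Since $j+j'=\ell-\ell_\beta\geq1$, adding the two estimates gives
\[
\sum_{\alpha\neq\beta}d_\alpha>(\gamma+\epsilon)(\ell-\ell_\beta).
\]
This contradicts \eqref{Budget}, and completes the proof of Theorem \ref{Main}.
\end{proof}

\begin{table}[ht]
\caption{Notation}
\begin{tabular}{l l}
\hline\hline
Symbol & Meaning\\
\hline
$\ell=r-1$, $d=g+\ell$ & length and degree of a surface\\
$g(r)$, $d(\ell)$ & least genus with $r$ ends; least degree with length $\ell$\\
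$M_\alpha$, $\Omega_{s,n}$ & pieces and sheets of a weak limit\\
$m(i)$ & number of pieces covering gap $i$\\
$k(s)$ & number of pieces passing through sheet $s$\\
$a_{\alpha,s}$, $a_s$ & limiting growth rates on sheet $s$\\
$f_\alpha$, $f$ & limiting vertical flux across the gaps, divided by $2\pi$\\
$\cR(i)$, $\cK(s)$ & repulsion in a gap; attraction across a sheet\\
$G=e^{h-i\nu}$, $\zeta=\rho e^{i\varphi}$ & Gauss map and horizontal position of a tower\\
\hline
\end{tabular}
\end{table}

\end{document}
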